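\documentclass[oneside,english]{amsart}
\usepackage[T1]{fontenc}
\usepackage{lmodern,geometry,mathrsfs,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newcommand{\E}{\mathbb E}
\renewcommand{\P}{\mathbb P}
\newcommand{\R}{\mathbb R}
\newcommand{\Sp}{\mathscr S}
\newcommand{\Es}{E_\star}
\newcommand{\Ls}{L^\star}
\newcommand{\G}{\mathcal G}
\newcommand{\C}{\mathcal C}
\newcommand{\I}{\mathcal I}
\newcommand{\cP}{\mathcal P}
\newcommand{\cN}{\mathcal N}
\newcommand{\bm}{\bar m}
\newcommand{\bs}{\boldsymbol\sigma}
\newcommand{\bE}{\mathbf E}
\newcommand{\TAP}{\mathrm{TAP}}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\diag}{diag}
\DeclareMathOperator{\Log}{Log}

\begin{document}
\title[Pure multi-species spherical spin glasses]{Pure multi-species spherical spin glasses: limit laws for the free energy at all temperatures}
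\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
The limiting free energy of the pure multi-species spherical $p$-spin models was computed by Subag under a convergence hypothesis, which Chen and Mourrat recently verified. We find the limit law of the partition function itself, for every pure model of degree at least three and at every temperature. Divided by its mean, it tends to $1$ at high temperature and to $1/2$ at the critical temperature. At low temperature the free energy has a logarithmic correction, the rescaled partition function tends to a stable law, and the Gibbs weights are Poisson--Dirichlet. The ground state has Gumbel fluctuations. All constants are explicit.
\end{abstract}
\maketitle

\section{Introduction}

The spherical pure $p$-spin model is a random homogeneous polynomial restricted to a sphere. In its multi-species version the coordinates are split into groups, each group lies on its own sphere, and the polynomial is homogeneous in each group. The free energy of these models is known up to an error $o(N)$ in the dimension $N$. In this paper we reduce the error to $o(1)$, in distribution.

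Fix a finite nonempty set of species $\Sp$ and integers $p_s\ge1$ with $|p|:=\sum_s p_s\ge3$. Let $N=\sum_sN_s$, and assume that each $\lambda_s:=N_s/N$ converges to a positive limit. Let $S_N$ be the product of the unit spheres of $\R^{N_s}$, and $\mu$ its uniform probability measure. The \emph{overlap} of two points is the vector $R(\sigma,\tau)=(\langle\sigma_s,\tau_s\rangle)_{s\in\Sp}$. For an array $J$ of i.i.d.\ standard normal variables, the \emph{Hamiltonian} is
\[
H(\sigma)=\sqrt N\Big\langle J,\bigotimes_{s\in\Sp}\sigma_s^{\otimes p_s}\Big\rangle,\qquad
\E H(\sigma)H(\tau)=N\xi(R(\sigma,\tau)),\qquad \xi(x)=\prod_{s\in\Sp}x_s^{p_s}.
\]
Up to a rescaling of the spheres, this is the model of \cite{TAP2}. The partition function and the Gibbs measure are
\[
Z_{N,\beta}=\int e^{\beta H}d\mu,\qquad dG=Z_{N,\beta}^{-1}e^{\beta H}d\mu.
\]
The group $\G=\{\varepsilon\in\{\pm1\}^\Sp:\xi(\varepsilon)=1\}$ acts on $S_N$ by sign changes and preserves $H$, so local maxima come in \emph{orbits} of size $|\G|$.

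Operations on vectors in $\R^\Sp$ are coordinatewise, and $a\cdot b=\sum_sa_sb_s$. For $q\in(0,1)^\Sp$ put
\[
V(q)=-\sum_s\lambda_s\log(1-q_s),\qquad U(q)=1+\sum_sp_s\frac{1-q_s}{q_s},\qquad \omega(q)=1-\frac12\sum_sp_s(1-q_s).
\]
We will see that $UV$ has a unique minimizer $q_c$. Define
\[
\Es=\sqrt{U(q_c)V(q_c)},\qquad y=\sqrt{\frac{V(q_c)}{U(q_c)}},\qquad \beta_c=\frac y{\sqrt{\xi(q_c)}},\qquad \Ls=y\,\frac{1-q_c}{q_c}.
\]
For $\beta\ge\beta_c$, let $Y_\beta$ be the unique solution $Y\geq y$ of $Y^2\xi(1+\Ls/Y)=\beta^2$, and set
\[
q_\beta=\frac{Y_\beta}{Y_\beta+\Ls},\qquad m=\frac y{Y_\beta},\qquad
F(\beta)=Y_\beta\Es-\frac12V(q_\beta)+\frac12\big(\beta^2-Y_\beta^2U(q_\beta)\big).
\]
The quantities $\Es$, $\beta_c$, $q_\beta$ and $F(\beta)$ are those of \cite[Theorems 1 and 2]{TAP2}. We also need the positive constants
\begin{gather*}
\Delta=\Big(1-\sum_sp_s\frac{1-q_{c,s}}{2-q_{c,s}}\Big)\prod_s(2-q_{c,s}),\qquad
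\kappa=\frac1{|\G|}\Big(\frac{\prod_s2(1-q_{c,s})}{2\pi\Delta}\Big)^{1/2},\\
A_\beta=\Big(\Delta\,\omega(q_\beta)\prod_s2(1-q_{\beta,s})\Big)^{-1/2}.
\end{gather*}
All of these are evaluated at $\lambda_s=N_s/N$, so no rate of convergence of $\lambda$ is needed. In limit laws, and when a fixed $\beta$ is compared with $\beta_c$, their limits are meant. We can now state the results.

\begin{thm}[Ground state]\label{thm:GS}
Let $u_N=N\Es-\frac1{2y}\log N$. The point process of the values $H(\sigma)-u_N$, with one $\sigma$ from each orbit of local maxima, converges in distribution to a Poisson process of intensity $\kappa e^{-yt}dt$. Moreover, for every $t\in\R$,
\[
\lim_{N\to\infty}\P\Big(\max_{S_N}H\le u_N+t\Big)=\exp\Big(-\frac\kappa ye^{-yt}\Big).
\]
\end{thm}

\begin{thm}[Free energy]\label{thm:FE}
The following hold as $N\to\infty$.
\begin{enumerate}
\item If $0<\beta<\beta_c$ is fixed, then $e^{-N\beta^2/2}Z_{N,\beta}\to1$ in probability.
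\item If $\sqrt N(\beta-\beta_c)\to b\in\R$ and $g$ is standard normal, then in probability
\[
e^{-N\beta^2/2}Z_{N,\beta}\to\P\big(g>b\sqrt{\xi(q_c)/\omega(q_c)}\,\big).
\]
In particular, the limit at $\beta=\beta_c$ is $1/2$.
\item If $\beta>\beta_c$ is fixed, then
\[
\log Z_{N,\beta}-NF(\beta)+\frac{\log N}{2m}\ \overset d\longrightarrow\ \log\mathcal S,
\]
where $\mathcal S$ is the positive $m$-stable variable with
\[
\E e^{-t\mathcal S}=\exp\Big(-\frac\kappa y\,\Gamma(1-m)\,\Delta^{m(5-m)/4}\,(|\G|A_\beta t)^m\Big),\qquad t\ge0.
\]
\end{enumerate}
\end{thm}

\begin{thm}[Gibbs measure]\label{thm:Gibbs}
Fix $\beta>\beta_c$ and a sufficiently small $\delta_0>0$. Let $B_i$ be the set of $\tau$ such that $\|R(\sigma,\tau)-\sqrt{q_\beta}\|_\infty\le\delta_0$ for some $\sigma$ in the $i$-th highest orbit of local maxima. Then $(G(B_i))_{i\ge1}$ converges in finite-dimensional distributions to a sequence with sum $1$, whose decreasing rearrangement has the Poisson--Dirichlet law $\mathrm{PD}(m,0)$. The law of the overlap under $\E G^{\otimes2}$ converges to
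\[
m\,\delta_{\mathbf 0}+\frac{1-m}{|\G|}\sum_{\varepsilon\in\G}\delta_{\varepsilon q_\beta}.
\]
\end{thm}

When all $p_s=1$, $N^{-1/2}\max H$ is the injective norm of the Gaussian tensor $J$, and Theorem \ref{thm:GS} gives its limit law for arbitrary aspect ratios. The assumption $|p|\ge3$ cannot be dropped: for $|p|=2$ the low-temperature fluctuations are Tracy--Widom, as Baik and Lee \cite{BL} showed for the bipartite model.

Subag \cite{TAP1,TAP2} proved that $N^{-1}\E\max H$ and $N^{-1}\E\log Z_{N,\beta}$ are asymptotic to $\Es$ and $F(\beta)$, assuming that the free energies of some auxiliary models converge. Chen and Mourrat \cite{CM} identified the limiting free energy of all multi-species spherical models, which made his result unconditional. The convex case had been settled by Bates and Sohn \cite{BS1}. For the ground state of pure models, upper bounds were given in \cite{McK,DM,Sto}. Matching lower bounds were given by Kivimae \cite{Kiv} for two species of large degrees, and by Bates and Sohn \cite{BS2} for special proportions $\lambda$. All of these results concern the order $N$.

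Finer results are known for a single species. Building on \cite{ABC,Sub2nd}, Subag and Zeitouni \cite{SZ} proved Theorem \ref{thm:GS} when $|\Sp|=1$. For $|\Sp|=1$ and sufficiently large $\beta$, Subag \cite{SubGibbs} proved that the Gibbs measure lives on bands around the highest maxima, and obtained the logarithmic correction and tightness of the free energy; see also the survey \cite{Survey}. Bands at higher temperatures were studied in \cite{BAJ}, and the high-temperature phase in \cite{JLM}. To our knowledge, Parts (2) and (3) of Theorem \ref{thm:FE}, and Theorem \ref{thm:Gibbs} in the whole range $\beta>\beta_c$, are new even for one species. The corresponding limit laws for the random energy model are due to Bovier, Kurkova and L\"owe \cite{BKL}.

Our proofs do not use the results of \cite{TAP2} or \cite{CM}, but they borrow several ideas. The decomposition into bands comes from \cite{SubGibbs}, and uniform concentration over many replicas from \cite{Land,TAP1}. Excluding correlated pairs of maxima by an interpolation bound on bands is an idea of Huang and Sellke \cite{HS}. Our interpolation bound is a one-step version of the contact-point argument of Mourrat \cite{Mou1,Mou2}.

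Section \ref{sec:TAP} introduces the functionals that govern local maxima and bands, and states the interpolation bound, which is proved in Section \ref{sec:UB}. Theorem \ref{thm:GS} is proved in Section \ref{sec:GS}, and Theorems \ref{thm:FE} and \ref{thm:Gibbs} in Section \ref{sec:FE}. The Appendix contains three deterministic inequalities.

\section{Local maxima and the TAP functional}\label{sec:TAP}

The proofs follow a simple picture. The highest local maxima are nondegenerate and nearly orthogonal, and for $\beta\ge\beta_c$ the partition function is a sum of contributions from bands around them. Each contribution is determined by the height of the maximum and the determinant of the Hessian there.

A \emph{mixture} is a polynomial $\zeta$ on $\R^\Sp$ with nonnegative coefficients and $\zeta(0)=0$. Let $H^\zeta$ be the centered Gaussian process with covariance $N\zeta(R)$. We abbreviate ``with probability tending to one'' by w.h.p., and ``with probability at least $1-e^{-cN}$'' by w.o.p. Two standard facts are used throughout.
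\begin{itemize}
\item If a Gaussian process has variance at most $a^2$, then its maximum and its log-partition function deviate from their means by more than $t$ with probability at most $2e^{-t^2/4a^2}$ (see \cite[Section 1.2]{Pan}).
\item On the product of the unit balls, $H^\zeta$ and its first three derivatives are uniformly $O(N)$, both w.o.p.\ and in $L^2$. This follows from a net bound on the injective norm.
\end{itemize}

For $m\in(0,1)$ write $\bm=1-m$ and $\phi_m(x)=\frac1m\log(1-\bm x)-\frac{\bm}m\log(1-x)$. The one-step Crisanti--Sommers bound is
\[
\cP(\zeta)=\inf_{m\in(0,1),\ x\in[0,1)^\Sp}\frac12\Big\{\zeta(1)-\bm\zeta(x)+\sum_s\lambda_s\phi_m(x_s)\Big\}.
\]

\begin{prop}\label{prop:UB}
For every mixture $\zeta$, every $a>0$ and every $K\in(0,\infty)^\Sp$,
\begin{align}
\frac1N\E\log\int e^{H^\zeta}d\mu&\le\cP(\zeta)+o(1),\label{eq:UB}\\
\frac2N\E\max H^\zeta&\le a\zeta(1)+K\cdot\nabla\zeta(1)+\frac1a\sum_s\lambda_s\log\Big(1+\frac a{K_s}\Big)+o(1).\label{eq:UB0}
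\end{align}
\end{prop}

The left-hand sides are equicontinuous in the coefficients of $\zeta$, and $\cP$ is continuous. Hence the bounds hold uniformly over bounded sets of coefficients.

We turn to the deterministic quantities. For $\eta\in\R$ define $L(\eta)\in(0,\infty)^\Sp$ and $\Theta(\eta)$ by
\[
p_sL_s(L_s+\eta)=\lambda_s,\qquad \Theta(\eta)=\eta+p\cdot L(\eta).
\]
Then $L'=-L/(2L+\eta)$, and $\Theta$ is convex. Let $\Xi=\nabla^2\xi(1)=pp^T-\diag(p)$ and $M=\diag(\lambda/L^2)-\Xi$. Lemmas \ref{lem:qc}--\ref{lem:TAP} are proved in the Appendix.

\begin{lem}\label{lem:qc}
The function $UV$ has a unique minimizer $q_c$ in $(0,1)^\Sp$. We have $\Ls=L(y)$ and $\Theta(y)=\Es$, and $\ell:=\Ls/y$ satisfies
\begin{equation}\label{eq:key}
\sum_sp_s\frac{3\ell_s}{6\ell_s+2}<1.
\end{equation}
\end{lem}

Inequality \eqref{eq:key} has the following consequences.
\begin{itemize}
\item $\Theta'(y)=1-\sum_sp_s\ell_s/(1+2\ell_s)>0$. By the rank-one determinant formula, at $\eta=y$ the matrix $M$ is positive definite and $\det M=\Delta\prod_s\lambda_s/L_s^2$.
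\item $\omega(q)>0$ for $q\ge q_c$. The logarithmic derivative of $Y^2\xi(1+\Ls/Y)$ is $\frac2Y\omega(\frac Y{Y+\Ls})$, so this function increases on $[y,\infty)$ and $Y_\beta$ is well defined.
\item Since $|p|\ge3$, some species has $\ell_s<2/3$, and hence $q_{\beta,s}\ge q_{c,s}>3/5$.
\end{itemize}

Let $\I$ be a small closed interval centered at $\Es$. For $E\in\I$, let $\eta=\eta(E)$ be the solution near $y$ of $\Theta(\eta)=E$, and let $L=L(\eta)$. Then $M>0$ and
\begin{equation}\label{eq:Dyson}
\lambda/L+\Xi L=Ep.
\end{equation}
The exponential growth rate of the number of local maxima at height $NE$ will be
\[
\Sigma(E)=\frac12\Big\{V\Big(\frac\eta{\eta+L}\Big)-\eta E\Big\},\qquad \Sigma(\Es)=0,\qquad \Sigma'(E)=-\eta .
\]

As in \cite{TAP2}, the band at overlap $\sqrt q$ from a point is described by the mixture
\[
\xi_q(x)=\xi(q+(1-q)x)-\xi(q)-\nabla\xi(q)\cdot\big((1-q)x\big),\qquad \xi_q(1)=1-\xi(q)U(q),
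\]
and by the functional
\[
\TAP(E,q)=\beta\sqrt{\xi(q)}\,E-\tfrac12V(q)+\tfrac12\beta^2\xi_q(1).
\]
With $r=\sqrt q$, $Y=\beta\xi(r)$ and $\Gamma=Y(1-q)/q$, differentiation gives
\begin{equation}\label{eq:grad}
\nabla_{\log r}\TAP=Y\,(Ep-\lambda/\Gamma-\Xi\Gamma).
\end{equation}

Let $\beta_0\ge\beta_c$, and let $(\beta,E)$ be close to $(\beta_0,\Es)$. Let $Y$ be the solution near $Y_{\beta_0}$ of $Y^2\xi(1+L/Y)=\beta^2$. Then $q=Y/(Y+L)$ has $\Gamma=L$, so it is a critical point by \eqref{eq:Dyson}. The Hessian in $\log r$ at this point is $-YMM'$, where $M'=2\diag(Y+L)-Lp^T$. The matrix $M'$ is similar to a diagonal matrix minus a symmetric rank-one matrix, and $\det M'=\omega(q)\prod_s2(Y+L_s)>0$. Its eigenvalues are therefore positive. Since $M>0$, the point $q$ is a nondegenerate local maximum. Denote its value by $\Psi(E)$. Then $\Psi'(E)=Y$, and at $(\beta_0,\Es)$,
\begin{equation}\label{eq:Hess}
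\Psi=F(\beta_0),\qquad \det(-\nabla_r^2\TAP)=\Delta\,\omega(q)\prod_s\frac{2\lambda_s}{(1-q_s)^2}.
\end{equation}

On the curve $Y=\eta$, the function $\Sigma+\Psi-\beta^2/2$ vanishes, and so does its $E$-derivative $Y-\eta$. Differentiating the equations for $Y$ and $\eta$ at $(\beta_c,\Es)$ gives $\omega(q_c)\,d(Y-\eta)=\sqrt{\xi(q_c)}\,d\beta-dE$. So, as $(\beta,E)\to(\beta_c,\Es)$,
\begin{equation}\label{eq:crit}
\Sigma(E)+\Psi(E)-\frac{\beta^2}2=-\frac{1+o(1)}{2\omega(q_c)}(E-E_\beta)^2,\qquad
E_\beta=\Es+\big(\sqrt{\xi(q_c)}+o(1)\big)(\beta-\beta_c).
\end{equation}

The next lemma will allow a second moment computation on the bands, down to $\beta_c$. The one after it will show that no other region competes with them.

\begin{lem}\label{lem:2nd}
There is $c>0$ such that $\beta_c^2\xi_{q_c}(x)\le-\frac{1-c}2\sum_s\lambda_s\log(1-x_s^2)$ for all $x\in(-1,1)^\Sp$.
\end{lem}

\begin{lem}\label{lem:TAP}
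Let $\beta>\beta_c$. Then $\cP(\beta^2\xi)\le F(\beta)$. Moreover, for $q\in(0,1)^\Sp$,
\[
\mathcal T(q):=\beta\sqrt{\xi(q)}\,\Es-\tfrac12V(q)+\cP(\beta^2\xi_q)\le F(\beta),
\]
and the inequality is strict unless $q=q_\beta$.
\end{lem}

\section{An upper bound without convexity: Proof of Proposition \ref{prop:UB}}\label{sec:UB}

To deduce \eqref{eq:UB0} from \eqref{eq:UB}, apply the latter to $\beta^2\zeta$ with $m=a/\beta$ and $x=1-K/\beta$, divide by $\beta$ and let $\beta\to\infty$. The gradient bound shows that the free energy divided by $\beta$ approximates the maximum, uniformly in $N$.

We prove \eqref{eq:UB}. Fix $m$ and $x$. Let $g_s\in\R^{N_s}$ be independent standard Gaussian vectors, and put $\mathsf Y_s(\sigma)=\sqrt N\langle g_s,\sigma_s\rangle$. For $t\in[0,1]$ and $h\in(0,\infty)^\Sp$ define
\[
Z=\int\exp\Big(\sqrt tH^\zeta+h\cdot\mathsf Y-\frac N2\big(t\zeta(1)+h\cdot h\big)\Big)d\mu,\qquad f(t,h)=\frac1{mN}\log\E Z^m.
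\]
Write $[\,\cdot\,]=\E(Z^m\langle\cdot\rangle)/\E Z^m$, where $\langle\cdot\rangle$ averages over independent samples $\sigma^1,\sigma^2,\dots$ from the Gibbs measure of $Z$. Let $R^{ij}=R(\sigma^i,\sigma^j)$. Gaussian integration by parts and direct differentiation give
\begin{equation}\label{eq:der}
\partial_tf=-\frac{\bm}2[\zeta(R^{12})]\le0,\qquad \partial_{h_s}f=-\bm h_s[R_s^{12}],\qquad
\partial_{h_s}^2f\ge-1+\frac mN\big[(\mathsf Y_s-[\mathsf Y_s])^2\big].
\end{equation}

First consider $t=0$. Let $b\ge1$ and let $z\in\R^n$ be centered Gaussian with covariance $I/(nb)$. Then
\[
e^{\|a\|^2/2nb}=\E e^{\langle a,z\rangle}\ge\P(\|z\|\ge1)\int_{\|\sigma\|=1}e^{\langle a,\sigma\rangle}d\sigma,\qquad
\P(\|z\|\ge1)\ge\frac c{b\sqrt n}\,e^{-\frac n2(b-1-\log b)}.
\]
Apply this in each species with $b=mw+1/(1-\bm x_s)$, where $w=h_s^2/\lambda_s$, and integrate over $g_s$. Up to an error $O(N^{-1}\log(Nb))$, the species contributes to $f(0,h)$ at most
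\[
\frac{\lambda_s}2\Big\{b-1+\frac{\bm}m\log b+\frac1m\log(1-\bm x_s)-w\Big\}.
\]
Using $\log b\le(1-x_s)b-1-\log(1-x_s)$, we obtain
\begin{equation}\label{eq:init}
f(0,h)\le\frac12\sum_s\big(\lambda_s\phi_m(x_s)-\bm x_sh_s^2\big)+o(1)(1+h\cdot h).
\end{equation}

Now fix a small $\epsilon>0$ and let
\[
\mathcal F(t,h)=f(t,h)+\frac{\bm}2\big(t\zeta(x)+x\cdot h^2\big)+\epsilon\sum_s\log h_s-\epsilon t.
\]
Apply \eqref{eq:init} with $x+2\epsilon/\bm$ in place of $x$. Since $\log h_s\le h_s^2/2$ and $\partial_tf\le0$, this shows that $\mathcal F$ attains its maximum, and that
\begin{equation}\label{eq:F0}
\sup_h\mathcal F(0,h)\le\frac12\sum_s\lambda_s\phi_m(x_s+2\epsilon/\bm)+o(1).
\end{equation}
We claim that for large $N$ the maximum is attained at $t=0$. Then $\mathcal F(1,h)$ is also bounded by the right-hand side of \eqref{eq:F0}. By Jensen's inequality, $f(1,h)\ge\frac1N\E\log\int e^{H^\zeta}d\mu-\frac12(\zeta(1)+h\cdot h)$. Taking $h_s=\epsilon$ and then $\epsilon\to0$ gives \eqref{eq:UB}.

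Suppose that a maximizer has $t>0$. By \eqref{eq:der}, at this point
\begin{equation}\label{eq:contact}
[\zeta(R^{12})]\le\zeta(x)-2\epsilon/\bm,\qquad [R_s^{12}]=x_s+\frac\epsilon{\bm h_s^2}.
\end{equation}
In particular $h_s^2\ge\epsilon/\bm$. The second-order condition then gives $\partial^2_{h_s}f\le1$, so the variance of $\mathsf Y_s$ under $[\,\cdot\,]$ is at most $2N/m$. For a bounded function $\Phi$ of $n$ samples, integration by parts gives
\[
[\mathsf Y_s(\sigma^1)\Phi]=Nh_s\Big[\Phi\Big(\sum_{l\le n}R_s^{1l}-(n-m)R_s^{1,n+1}\Big)\Big].
\]
Put $\hat R=R_s-[R_s^{12}]$. The concentration of $\mathsf Y_s$ yields identities of Ghirlanda--Guerra type \cite{GG}:
\[
\Big[\Phi\Big(\sum_{l=2}^n\hat R^{1l}-(n-m)\hat R^{1,n+1}\Big)\Big]=o(1).
\]
Let $P$ be a monomial, and set
\[
C_2=[\hat R^{12}P(R^{12})],\qquad C_1=[\hat R^{13}P(R^{12})],\qquad C_0=[\hat R^{34}P(R^{12})].
\]
The choices $(n,\Phi)=(2,P(R^{12}))$ and $(3,P(R^{23}))$ give $C_2=(2-m)C_1+o(1)$ and $2C_1=(3-m)C_0+o(1)$. We can write $P(R(\sigma,\tau))$ as the scalar product of tensor products $\pi(\sigma)$ and $\pi(\tau)$. Therefore
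\[
\frac{1-m}{3-m}\,C_2+o(1)=C_2-2C_1+C_0=\Big[\big\|\langle\sigma_s\otimes\pi\rangle-\langle\sigma_s\rangle\otimes\langle\pi\rangle\big\|^2\Big]\ge0.
\]
That is, $[R_s^{12}P(R^{12})]\ge[R_s^{12}][P(R^{12})]-o(1)$. Since $[R_s^{12}]\ge x_s\geq0$, induction on the degree gives $[\zeta(R^{12})]\ge\zeta(x)-o(1)$. This contradicts \eqref{eq:contact}.\qed

\section{Proof of Theorem \ref{thm:GS}}\label{sec:GS}

Let $NW(\sigma)$ be the restriction of the Euclidean Hessian of $H$ to the tangent space at $\sigma$. We identify $a\in\R^\Sp$ with the diagonal matrix that equals $a_s$ on the tangent directions of species $s$. By homogeneity, the Riemannian Hessian is $NW(\sigma)-H(\sigma)p$.

For fixed $\sigma$, the value $H(\sigma)$, the spherical gradient and $W=W(\sigma)$ are independent. The gradient has covariance $Np$. The entries $W_{ij}$, $i\le j$, are independent with variance $(1+\delta_{ij})\Xi_{ss'}/N$, where $s,s'$ are the species of $i,j$.

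For a small $c_0>0$, let $\Log$ be the $C^1$ function that equals $\log$ on $[c_0,\infty)$ and is affine on $(-\infty,c_0]$. For $E\in\I$ define
\[
X(E,W)=\tr\Log(Ep-W)-\chi(E),\qquad \chi(E)=\sum_s(N_s-1)\log\frac{\lambda_s}{L_s}+\frac N2L\cdot\Xi L.
\]
Write $X(\sigma)=X(H(\sigma)/N,W(\sigma))$ and $v=-2\log\Delta$.

\begin{lem}\label{lem:det}
For small $c_0$, the following hold uniformly in $E\in\I$. W.o.p., $Ep-W\ge2c_0$. The trace of the $s$-th diagonal block of $(Ep-W)^{-1}$ is $N(L_s+o(1))$ in probability. All moments of $e^{X(E,W)}$ are bounded. If $E\to\Es$, then $X(E,W)$ converges in law to $\cN(-v/4,v)$.
\end{lem}

Let $\C$ be the set of local maxima with $H(\sigma)/N\in\I$, and $\C_\epsilon$ the subset with $|H(\sigma)/N-\Es|\le\epsilon$. For $\bs\in S_N^k$ put $\varrho=\max_{i\ne j}\|R(\sigma^i,\sigma^j)\|_\infty$, with $\varrho=0$ if $k=1$. For $\bE\in\I^k$, let $\P_{\bs,\bE}$ be the law of $H$ conditioned on each $\sigma^i$ being a critical point of height $NE_i$. Set
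\[
D_i=e^{-\chi(E_i)}\det(E_ip-W(\sigma^i))\,\mathbf 1\{W(\sigma^i)<E_ip\}.
\]
Then $0\le D_i\le e^{X(\sigma^i)}$, with equality on the right if $E_ip-W(\sigma^i)\ge c_0$.

\begin{lem}\label{lem:KR}
For each $k\ge1$ there is $\delta_k>0$ such that, for any measurable $\varphi=\varphi(\bs,H)\ge0$,
\begin{equation}\label{eq:KR}
\E\sum_{\bs\in\C^k:\,\varrho<\delta_k}\varphi=\int_{\varrho<\delta_k}\int_{\I^k}e^{O(N\varrho^3+\varrho^2)}\,\E_{\bs,\bE}\Big[\varphi\prod_iD_i\Big]\prod_i\rho(E_i)N\,dE_i\,d\mu^{\otimes k}(\bs),
\end{equation}
where, uniformly on $\I$,
\[
\rho(E)=\frac{1+o(1)}{\sqrt{2\pi N}}\prod_s\Big(\frac{2L_s}{L_s+\eta}\Big)^{1/2}e^{N\Sigma(E)}.
\]
Under $\P_{\bs,\bE}$ with $\varrho<\delta_k$, all moments of $e^{X(\sigma^i)}$ are bounded, and $E_ip-W(\sigma^i)\ge c_0$ w.o.p. If $\varrho\to0$ and $E_i\to\Es$, then the $X(\sigma^i)$ converge in law to independent $\cN(-v/4,v)$ variables.
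\end{lem}

Call a local maximum $\sigma$ \emph{$(\delta,\epsilon)$-isolated} if
\begin{itemize}
\item[(i)] no critical point $\tau\ne\sigma$ has $\|R(\sigma,\tau)-1\|_\infty<\delta$;
\item[(ii)] $H(\tau)<N(\Es-\epsilon)$ whenever $R(\sigma,\tau)$ is at $\|\cdot\|_\infty$-distance at least $\delta$ from $\{0\}\cup\G$.
\end{itemize}

\begin{lem}\label{lem:iso}
For each $k$ and each small $\delta>0$ there is $\epsilon>0$ with the following property. Uniformly over $\varrho\le\epsilon$ and $|E_i-\Es|\le\epsilon$, all the $\sigma^i$ are $(\delta,\epsilon)$-isolated w.o.p.\ under $\P_{\bs,\bE}$.
\end{lem}

Assume the three lemmas. By \eqref{eq:UB0} with $(a,K)=(y,\Ls)$, $\max H\le N(\Es+o(1))$ in probability. Fix a small $\delta$. By \eqref{eq:KR} with $k=1$ and the Cauchy--Schwarz inequality, for small $\epsilon$ the expected number of points in $\C_\epsilon$ that are not $(\delta,\epsilon)$-isolated is at most $e^{(C\epsilon-c)N}$. Here $c>0$ does not depend on $\epsilon$. Hence, for every small $\delta$ and all sufficiently small $\epsilon$, w.h.p.
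\begin{equation}\label{eq:good}
\max H<N(\Es+\epsilon)\quad\text{and all points of $\C_\epsilon$ are $(\delta,\epsilon)$-isolated.}
\end{equation}
Two isolated points of $\C_\epsilon$ either lie in one orbit or satisfy $\|R\|_\infty<\delta$. Moreover, on the event \eqref{eq:good},
\begin{equation}\label{eq:near}
H(\tau)>N(\Es-\epsilon)\quad\Longrightarrow\quad\|R(\sigma,\tau)-1\|_\infty<\delta\ \text{ for some }\sigma\in\C_\epsilon.
\end{equation}
To see this, let $\sigma$ maximize $H$ on the connected component of $\tau$ in $\{H>N(\Es-\epsilon)\}$, and use (ii).

We now prove a marked version of the Poisson limit:
\begin{equation}\label{eq:PPP}
\sum_{\sigma\in\C/\G}\delta_{(H(\sigma)-u_N,\,X(\sigma))}\ \overset d\longrightarrow\ \mathrm{PPP}(\nu),\qquad \nu=\kappa e^{-yt}dt\otimes\cN(3v/4,v).
\end{equation}
Let $\varphi:\R^2\to[0,1]$ be continuous with compact support. Fix $k_0$ and take $\delta\le\min_{k\le k_0}\delta_k$ small. For $k\le k_0$, sum $\prod_i\varphi(H(\sigma^i)-u_N,X(\sigma^i))$ over the ordered $k$-tuples of distinct orbits of isolated maxima. This equals $|\G|^{-k}$ times the sum over the $k$-tuples of isolated maxima with $\varrho<\delta$.

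Since $\mu^{\otimes k}(\varrho>a)\le Ce^{-cNa^2}$, the factor $e^{O(N\varrho^3+\varrho^2)}$ in \eqref{eq:KR} is uniformly integrable and tends to $1$. Also,
\[
\rho\Big(\frac{u_N+t}N\Big)\to|\G|\,\kappa\,\Delta^{1/2}e^{-yt},\qquad e^x\,\cN(-v/4,v)(dx)=\Delta^{-1/2}\cN(3v/4,v)(dx).
\]
By Lemmas \ref{lem:KR} and \ref{lem:iso}, the expectation of the sum therefore tends to $(\int\varphi\,d\nu)^k$. Using Bonferroni's inequalities and \eqref{eq:good}, and then letting $k_0\to\infty$, we get $\E\prod_{\C/\G}(1-\varphi)\to\exp(-\int\varphi\,d\nu)$. This proves \eqref{eq:PPP}.

By \eqref{eq:KR}, the marks $X(\sigma)$ are tight when the height is in a bounded window around $u_N$. Since $\Sigma'\le-c$ on $\I$, the expected number of points of $\C$ above $u_N+T$ is at most $Ce^{-cT}$. Together with \eqref{eq:good}, this proves Theorem \ref{thm:GS}.\qed

\subsection{Proof of Lemma \ref{lem:det}}

Let $W_t$ be a matrix Brownian motion with $W_1=W$, and put $z(t)=\lambda/L+t\Xi L$. By \eqref{eq:Dyson}, $z(1)=Ep$.

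On the set $\{\|x_s\|^2=a_s\}$, the process $\frac N2\langle x,W_tx\rangle$ has mixture $\zeta(u)=\frac t2(au)\cdot\Xi(au)$. Let $g\in(0,\infty)^\Sp$. Apply \eqref{eq:UB0} with $K_s=g_s/a_s$, letting its scalar parameter tend to zero. This bounds the expected maximum of $\langle x,W_tx\rangle$ by $a\cdot(\lambda/g+t\Xi g)+o(1)$.

Choose $g=L+\theta M^{-1}1$ with $\theta$ small. As $M>0$ has nonpositive off-diagonal entries, the vector $M^{-1}1$ is positive. Hence $\lambda/g+t\Xi g\le z(t)-\theta/2$ for all $t\le1$. We use concentration on a finite net of values of $(a,t)$, and Doob's inequality between the net times. It follows that w.o.p.\ $z(t)-W_t>2c_0$ for all $t\le1$. Stop all processes when this fails.

Let $\mathsf G=(z(t)-W_t)^{-1}$, with blocks $\mathsf G_{ss'}$. Put $g_s(t)=N^{-1}\tr\mathsf G_{ss}$ and $Q_{ss'}(t)=N^{-1}\|\mathsf G_{ss'}\|_F^2$. It\^o's formula gives
\[
dg=Q\,\Xi(g-L)\,dt+O(N^{-1})\,dt+d\mathcal M',\qquad g(0)=L+O(N^{-1}),
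\]
where the martingale $\mathcal M'$ has quadratic variation $O(N^{-2})$. By Gr\"onwall's inequality, $\E\|g-L\|^2=O(N^{-2})$. Similarly,
\[
d\log\det(z(t)-W_t)=d\mathcal M-\frac14d\langle\mathcal M\rangle+\frac N2\big\{L\cdot\Xi L-(g-L)\cdot\Xi(g-L)\big\}dt,
\]
where $d\mathcal M=-\tr(\mathsf G\,dW_t)$ and $d\langle\mathcal M\rangle=2\tr(\Xi Q)\,dt$. Thus $X(E,W)=\mathcal M_1-\frac14\langle\mathcal M\rangle_1+o(1)$ in probability.

The proof that $g(t)-L\to0$ used only $M>0$, so it applies to all nearby vectors $L$. Viewed as a function of $z$, the vector $g$ has Jacobian $-Q$ and bounded second derivatives. It follows that $Q(t)-(\diag(\lambda/L^2)-t\Xi)^{-1}\to0$ in probability. Integrating in $t$,
\[
\langle\mathcal M\rangle_1=-2\log\det\big(I-\Xi\diag(L^2/\lambda)\big)+o(1).
\]
The martingale central limit theorem now gives tightness of $X(E,W)$, and the stated limit when $E\to\Es$. Finally, $X(E,W)$ is a Lipschitz function of $\sqrt NW$ in the Frobenius norm, with a bounded constant. Gaussian concentration therefore bounds the moments of $e^X$.\qed

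\subsection{Proof of Lemma \ref{lem:KR}}

Let $\mathcal V$ be the vector of the $k$ values and $k$ spherical gradients, with each coordinate normalized to have variance one. Its covariance is $I+\mathcal E$, where $\mathcal E$ only couples different points. Differentiating $\xi$ and using $|p|\ge3$, we find the following.
\begin{itemize}
\item The value--value entries of $\mathcal E$ are $O(\varrho^3)$.
\item The value--gradient blocks have norm $O(\varrho^2)$.
\item Each gradient--gradient block is the sum of a matrix of norm $O(\varrho^2)$ and a matrix of bounded rank and norm $O(\varrho)$.
\end{itemize}
Hence $\log\det(I+\mathcal E)=O(N\varrho^4+\varrho^2)$. Let $\mathbf v$ be the value of $\mathcal V$ prescribed by the conditioning. The density of $\mathcal V$ at $\mathbf v$ is $e^{O(N\varrho^3+\varrho^2)}$ times the product of the one-point densities.

Now apply the Kac--Rice formula \cite[Chapter 6]{AW}. Since $H$ is linear in finitely many Gaussian variables and $\mathcal V$ is nondegenerate, the formula holds for any nonnegative measurable weight, by the coarea formula. Also, the critical points are a.s.\ nondegenerate, by Sard's theorem. We obtain \eqref{eq:KR} with
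\[
\rho(E)=\mathrm{Vol}(S_N)\,\frac{e^{-NE^2/2}}{\sqrt{2\pi N}}\,e^{\chi(E)}\prod_s\Big(\frac N{2\pi p_s}\Big)^{(N_s-1)/2}.
\]
Its asymptotics follow from Stirling's formula and the identity $Ep\cdot L-L\cdot\Xi L=1$, a consequence of \eqref{eq:Dyson}.

By Gaussian regression, the conditioned process can be realized from the unconditioned one as
\begin{equation}\label{eq:reg}
H(\tau)+N\sum_j\Big\{\alpha_j\,\xi(R(\sigma^j,\tau))+\sum_s\partial_s\xi(R(\sigma^j,\tau))\langle\gamma_{j,s},\tau_s\rangle\Big\},\qquad\gamma_{j,s}\perp\sigma^j_s.
\end{equation}
Here $(\alpha,\gamma)$ equals $N^{-1/2}(I+\mathcal E)^{-1}(\mathbf v-\mathcal V)$, up to the constant factors $p_s^{-1/2}$. It is Gaussian with covariance $O(1/N)$, and $\E\alpha=O(1)$, $\|\E\gamma\|=O(\varrho^2)$.

The term $j=i$ does not change $W(\sigma^i)$. A term $j\ne i$ changes it by a matrix of bounded rank and of norm at most
\[
C\varrho(|\alpha|+\|\gamma\|)+C\max_s|\langle\gamma_{j,s},\sigma_s^i\rangle|.
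\]
This bound has mean $O(\varrho+N^{-1/2})$ and Gaussian tails on the scale $N^{-1/2}$. Since $\tr\Log$ is Lipschitz in the trace norm, the gap and the moment bounds follow from Lemma \ref{lem:det}.

It remains to show that the unconditioned variables $X_i=X(E_i,W(\sigma^i))$ are asymptotically independent as $\varrho\to0$. Consider the covariance of smooth bounded test functions of $X_1$ and of $(X_2,\dots,X_k)$. The Gaussian covariance formula writes it as an average of bounded multiples of
\[
\mathrm{Cov}\big(\tr A_1W(\sigma^1),\,\tr A_2W(\sigma^j)\big),\qquad j\ne1,
\]
with fixed matrices $A_1,A_2$ of bounded operator norm. This covariance is $N^{-1}$ times the fourth derivative of $\xi(R(\sigma^1,\sigma^j))$, contracted with $A_1$ and $A_2$. The terms containing $\nabla^2\xi(R)=O(\varrho)$ involve a trace of size $O(N)$. All other terms involve only bounded bilinear forms in $\sigma^1$ and $\sigma^j$. The covariance is thus $O(\varrho+1/N)$, and induction on $k$ completes the proof.\qed

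\subsection{Proof of Lemma \ref{lem:iso}}

Property (i) follows from the gap in Lemma \ref{lem:KR} and the bound on third derivatives, which also holds for \eqref{eq:reg}. For (ii), we may assume that $\varrho=0$ and $E_j=\Es$. Indeed, orthonormalizing the $\sigma^j$ in each species and changing the $E_j$ alters \eqref{eq:reg} by $O(\epsilon N)$, uniformly and w.o.p.

Consider the slice on which $R(\sigma^j,\tau)=r^j$ for $j\le k$. Put $q^j=(r^j)^2$, $q=\sum_jq^j$ and $d=\sum_j\nabla\xi(q^j)$, and assume that $q_s<1$ for all $s$. The slice is a product of spheres of dimensions $N_s-k-1$. On it, the conditioned process has mean $N\Es\sum_j\xi(r^j)$. Its covariance is a constant plus $N\zeta$, where
\[
\zeta(x)=\xi(q+(1-q)x)-\xi(q)-d\cdot\big((1-q)x\big).
\]
This is a mixture, since $d\le\nabla\xi(q)$. Apply \eqref{eq:UB0} with $a=y$ and $K=\Ls/(1-q)$:
\[
\frac2N\E\max H^\zeta\le2\Es-y\xi(q)-d\cdot(\Ls+y-yq)-\frac1yV(q_cq)+o(1).
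\]
We have $V(q_cq)\ge\sum_jV(q_cq^j)$. We also have
\[
\xi(q)\ge\sum_j\big\{\xi(q^j)+\nabla\xi(q^j)\cdot(q-q^j)\big\}.
\]
Indeed, the $j$-th summand collects those terms in the expansion of $\xi(\sum_iq^i)$ in which all factors but at most one come from $q^j$. These collections are disjoint because $|p|\ge3$. Hence the expected maximum of $H/N$ on the slice is at most $\Es-\sum_j\Lambda(r^j)+o(1)$, where
\[
\Lambda(r)=\frac y2\,\xi(r^2)U(q_cr^2)+\frac1{2y}V(q_cr^2)-\Es\xi(r).
\]
Here $\xi(r^2)U(q_cr^2)$ is a polynomial, so $\Lambda$ is continuous on $[-1,1]^\Sp$.

If $\xi(r)\le0$ and $r\ne0$, then clearly $\Lambda(r)>0$. If $\xi(r)>0$, then
\[
\Lambda(r)\ge\xi(r)\Big(\sqrt{(UV)(q_cr^2)}-\Es\Big),
\]
which by Lemma \ref{lem:qc} is positive unless $r\in\G$. Thus $\Lambda\ge0$, and $\Lambda$ is bounded below by a positive constant at distance at least $\delta$ from $\{0\}\cup\G$. Concentration on a finite net of slices and the gradient bound give (ii).\qed

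\section{Proof of Theorems \ref{thm:FE} and \ref{thm:Gibbs}}\label{sec:FE}

Let $\beta\to\beta_0\ge\beta_c$. Fix a small $\delta_0>0$, and then shrink $\I$ as needed. Define the band around $\sigma$ and its weight by
\[
B(\sigma)=\big\{\tau:\|R(\sigma,\tau)-\sqrt{q_{\beta_0}}\|_\infty\le\delta_0\big\},\qquad Z(\sigma)=\int_{B(\sigma)}e^{\beta H}d\mu.
\]
Bands around distinct points of one orbit are disjoint. So are bands around nearly orthogonal points, because $q_{\beta_0,s}>3/5$ for some $s$. We fix $\delta$ and $\epsilon$ small enough that \eqref{eq:good} holds w.h.p.\ and that the bands around the isolated points of $\C_\epsilon$ are disjoint.

\begin{lem}\label{lem:band}
Uniformly in $E\in\I$, $\E_{\sigma,E}Z(\sigma)^2\le Ce^{2N\Psi(E)}$. If $E\to\Es$, then in $\P_{\sigma,E}$-probability
\begin{equation}\label{eq:band}
e^{-N\Psi(E)}Z(\sigma)-A_{\beta_0}e^{-X(\sigma)/2-v/4}\to0.
\end{equation}
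In this case, independent samples $\tau,\tau'$ from $G(\,\cdot\,|B(\sigma))$ satisfy $R(\sigma,\tau)\to\sqrt{q_{\beta_0}}$ and $R(\tau,\tau')\to q_{\beta_0}$ in probability.
\end{lem}

\begin{lem}\label{lem:loc}
If $\beta=\beta_0>\beta_c$, then $G\big(\bigcup_{\sigma\in\C_\epsilon}B(\sigma)\big)\to1$ in probability.
\end{lem}

\emph{Low temperature.} Let $\beta>\beta_c$ and $a_N=N^{-1/2m}e^{NF(\beta)}$. Since $\Psi'(\Es)=Y_\beta$, we have $e^{N\Psi((u_N+t)/N)}\sim a_Ne^{Y_\beta t}$ for bounded $t$. On $\I$ we have $(\Sigma+\Psi)'=Y-\eta\ge c>0$. So by \eqref{eq:KR}, Lemma \ref{lem:band} and Cauchy--Schwarz, the bands around the points of $\C$ below $u_N-T$ have expected total weight at most $Ca_Ne^{-cT}$.

By \eqref{eq:KR} again, w.h.p.\ the approximation \eqref{eq:band} holds at all local maxima with $|H(\sigma)-u_N|\le T$. Let $(t_i,X_i)$ be the points of the Poisson process \eqref{eq:PPP}. Letting $T\to\infty$, we obtain
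\begin{equation}\label{eq:sum}
a_N^{-1}\sum_{\sigma\in\C_\epsilon}Z(\sigma)\ \overset d\longrightarrow\ \mathcal S=|\G|A_\beta\sum_ie^{Y_\beta t_i-X_i/2-v/4},
\end{equation}
jointly with the summands of the highest orbits. Since $\E e^{-m(X_i/2+v/4)}=\Delta^{m(5-m)/4}$, the summands of $\mathcal S$ form a Poisson process in which the mean number of points above $x$ is
\[
\frac\kappa y\,(|\G|A_\beta)^m\Delta^{m(5-m)/4}x^{-m}.
\]
Together with Lemma \ref{lem:loc}, this proves Part (3) of Theorem \ref{thm:FE} and the first assertion of Theorem \ref{thm:Gibbs}.

By Lemma \ref{lem:band}, on each of the highest bands the component of $\tau$ orthogonal to the center has a second moment matrix of norm $o(1)$. Samples from $B(\sigma)$ and $B(\sigma')$ therefore have overlap $q_\beta R(\sigma,\sigma')+o(1)$. For distinct orbits $R(\sigma,\sigma')\to0$, since $\delta$ in \eqref{eq:good} is arbitrary. The bands of one orbit have equal weights, and the squares of $\mathrm{PD}(m,0)$ weights have expected sum $1-m$. This gives the overlap law.

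\emph{The critical window.} For a bounded interval $I$, let $\mathcal Z(I)$ be the sum of $e^{-N\beta^2/2}Z(\sigma)$ over the isolated local maxima with $(H(\sigma)-N\Es)/\sqrt N\in I$. For $X\sim\cN(-v/4,v)$ we have $\E e^{X/2-v/4}=\Delta^{1/2}$. Moreover, as $E\to\Es$,
\[
\rho(E)A_{\beta_c}\Delta^{1/2}\sim(2\pi N\omega(q_c))^{-1/2}e^{N\Sigma(E)}.
\]
Hence Lemmas \ref{lem:KR}--\ref{lem:band} and \eqref{eq:crit} give
\[
\E\mathcal Z(I)\to\nu_b(I),\qquad\nu_b=\cN\big(b\sqrt{\xi(q_c)},\,\omega(q_c)\big).
\]
The variable $e^{-N\beta^2/2}Z_{N,\beta}$ has mean one, and it dominates $\mathcal Z([-T,T])$ because the bands are disjoint. Their $L^1$ distance therefore tends to $1-\nu_b([-T,T])$. By Theorem \ref{thm:GS}, $\mathcal Z([0,T])=0$ w.h.p. So it suffices to prove that $\mathcal Z(I)\to\nu_b(I)$ in probability for $I=[-T,-1/T]$.

By \eqref{eq:band} and uniform integrability, we may replace $Z(\sigma)$ by $A_{\beta_c}e^{N\Psi(E)}\min\{e^{-X(\sigma)/2-v/4},T'\}$, where $E=H(\sigma)/N$. The resulting $L^1$ error vanishes as $N\to\infty$ and then $T'\to\infty$. Consider the second moment of the new sum. By Lemma \ref{lem:KR} with $k=2$, pairs from distinct orbits contribute at most $1+o(1)$ times the square of the mean. Pairs from one orbit contribute $o(1)$, since by \eqref{eq:crit} each summand is at most $Ce^{-N\Sigma(E)}\le Ce^{-c\sqrt N}$. Chebyshev's inequality proves Part (2).

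\emph{High temperature.} Let $\beta<\beta'=\beta+\theta<\beta_c$. Splitting $\beta_cH$ into two independent parts, Jensen's inequality gives $\E\log Z_{N,\beta_c}\le\E\log Z_{N,\beta'}+\frac N2(\beta_c^2-\beta'^2)$. So by Part (2), $\frac1N\log Z_{N,\beta'}\to\beta'^2/2$ in probability.

Fix $e\in S_N$ and let $H_a=H+Na\,\xi(R(e,\cdot))$. The law of $H_a$ is the law of $H$ tilted by $e^{aH(e)}$. On rotation invariant events, this is the same as tilting by $Z_{N,a}$. Hence the event $|\frac1N\log\int e^{\beta'H_{\beta'}}d\mu-\beta'^2/2|\le\epsilon'$ has probability at least $\frac12e^{-\epsilon'N}$, for each $\epsilon'>0$ and large $N$. By concentration, $\frac1N\log\int e^{\beta'H_{\beta'}}d\mu\to\beta'^2/2$ in probability.

Fix a small $\gamma>0$. Call $\sigma$ \emph{good} if $H(\sigma)\ge N(\beta-\theta)$ and
\[
\int\mathbf 1\big\{H(\tau)\ge N(\beta-\theta),\ \xi(R(\sigma,\tau))\ge\gamma\big\}e^{\beta H(\tau)}d\mu(\tau)\le N^{-1}e^{N\beta^2/2}.
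\]
For $(H,\sigma)=(H_\beta,e)$, on the domain of integration we have $\beta H_\beta\le\beta'H_{\beta'}-N\theta(\beta-\theta+\beta'\gamma)$. The integral is then at most $\exp N\big(\frac12\beta^2+\frac32\theta^2-\theta\beta'\gamma+o(1)\big)$. So for small $\theta$, the point $e$ is good for $H_\beta$ w.h.p.

Let $Z'$ be the integral of $e^{\beta H-N\beta^2/2}$ over the good points. We have shown that $\E Z'\to1$. Moreover,
\[
\E Z'^2\le\frac1N+\int e^{N\beta^2\xi(R)}\mathbf 1\{\xi(R)<\gamma\}\,d\mu^{\otimes2}.
\]
On $\{\xi(R)<\gamma\}$ we have $\xi(R)\le\gamma^{1/3}\|R\|_\infty^2$, and $N\xi(R)\to0$ in $\mu^{\otimes2}$-probability. For small $\gamma$, the integral therefore tends to $1$. Thus $Z'\to1$ in $L^2$. The remainder $e^{-N\beta^2/2}Z_{N,\beta}-Z'$ is nonnegative with mean $o(1)$, which proves Part (1).\qed

\subsection{Proof of Lemma \ref{lem:band}}

Write $\tau_s=r_s\sigma_s+\sqrt{1-r_s^2}\,x_s$, where $x_s$ is a unit vector orthogonal to $\sigma_s$. Under $\P_{\sigma,E}$,
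\[
\beta H(\tau)=N\beta E\xi(r)+H_r(x),
\]
where $H_r$ is centered. The covariance $N^{-1}\E H_r(x)H_{r'}(x')$ consists of the terms of degree at least two in $R=R(x,x')$ of
\[
\beta^2\xi\big(rr'+\sqrt{(1-r^2)(1-r'^2)}\,R\big).
\]
Put $H_a^{(2)}(x)=\frac N2\langle\sqrt a\,x,W\sqrt a\,x\rangle$. The quadratic part of $H_r$ is $H^{(2)}_\Gamma$, with $\Gamma$ as in \eqref{eq:grad}. Let $z(r)$ and $z_2(a)$ be the averages over $x$ of $e^{H_r}$ and $e^{H_a^{(2)}}$, each divided by its expectation. Then
\begin{equation}\label{eq:Lap}
Z(\sigma)=(1+o(1))\int_{\|r-\sqrt{q_{\beta_0}}\|_\infty\le\delta_0}e^{N\TAP(E,r^2)}z(r)\prod_s\sqrt{\frac{N_s}{2\pi}}\,\frac{dr_s}{(1-r_s^2)^{3/2}}.
\end{equation}

The product of any two of the variables $z(r)$, $z_2(a)$ has expectation $\E e^{N\zeta(R)}$. Here $\zeta$ is a mixture without linear terms, and $R$ has density proportional to $\prod_s(1-R_s^2)^{(N_s-4)/2}$. Note that
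\[
\beta^2\xi_{q_\beta}(x)=Y_\beta^2\big\{\xi(1+\Ls x/Y_\beta)-1-p\cdot(\Ls x)/Y_\beta\big\}.
\]
The coefficients of this polynomial are nonincreasing in $\beta\ge\beta_c$, and its quadratic part is $\frac12(\Ls x)\cdot\Xi(\Ls x)$. So for $r$ near $\sqrt{q_{\beta_0}}$ and $a$ near $\Ls$, the coefficients of $\zeta$ are at most $1+c$ times those of $\beta_c^2\xi_{q_c}$, with $c$ as in Lemma \ref{lem:2nd}.

By that lemma and dominated convergence in the variable $\sqrt NR$, all these expectations are bounded. They tend to $\Delta^{-1/2}$ as $N\to\infty$, $r\to\sqrt{q_{\beta_0}}$ and $a\to\Ls$. In this limit, therefore,
\begin{equation}\label{eq:L2}
z(r)-z_2(\Ls)\to0\quad\text{and}\quad z_2(a)-z_2(\Ls)\to0\quad\text{in }L^2.
\end{equation}
Laplace's method in \eqref{eq:Lap}, with Minkowski's inequality, gives the second moment bound. With \eqref{eq:Hess} and \eqref{eq:L2}, it also gives $e^{-N\Psi(E)}Z(\sigma)-A_{\beta_0}z_2(\Ls)\to0$ in $L^2$ as $E\to\Es$.

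To identify $z_2(\Ls)$, work on the event $Ep-W\ge2c_0$. There $e^{-X/2}$ is a deterministic multiple of
\[
\int e^{-N\langle x,(Ep-W)x\rangle/2}dx.
\]
By Lemma \ref{lem:det}, the corresponding Gaussian measure concentrates on $\|x_s\|^2=\Ls_s+o(1)$. So, up to a factor $1+o(1)$, we may restrict $a=(\|x_s\|^2)_s$ to a small fixed neighborhood of $\Ls$. In polar coordinates the integral becomes a deterministic multiple of
\[
\int\exp\Big\{\frac N2\Big(\lambda\cdot\log a-Ep\cdot a+\frac12a\cdot\Xi a\Big)\Big\}z_2(a)\prod_sa_s^{-3/2}da_s.
\]
By \eqref{eq:Dyson} and $M>0$, the exponent has a nondegenerate maximum at $a=L$. Thus \eqref{eq:L2} gives $e^{-X/2}(1+o(1))=c_N(z_2(\Ls)+o(1))$ in probability, for some deterministic $c_N$. The variable $z_2(\Ls)$ has mean one and is bounded in $L^2$, while $X$ converges in law to $\cN(-v/4,v)$. Hence $c_N\to e^{v/4}$, which proves \eqref{eq:band}.

For the last assertion, let $\theta>0$. The part of \eqref{eq:Lap} with $\|r-\sqrt{q_{\beta_0}}\|_\infty>\theta$ has expectation $o(e^{N\Psi})$. By Lemma \ref{lem:2nd}, the part of $Z(\sigma)^2$ with $\|R(x,x')\|_\infty>\theta$ has expectation $o(e^{2N\Psi})$. By \eqref{eq:band}, $e^{N\Psi}/Z(\sigma)$ is tight, and the assertion follows.\qed

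\subsection{Proof of Lemma \ref{lem:loc}}

The convergence \eqref{eq:sum} was proved without this lemma, and it bounds $Z_{N,\beta}$ from below. Proposition \ref{prop:UB} and Lemma \ref{lem:TAP} bound it from above. So $\frac1N\log Z_{N,\beta}-F(\beta)\to0$ in probability for every $\beta>\beta_c$. The function $F$ is differentiable, with $F'(\beta)=\beta(1-\bm\xi(q_\beta))$. By convexity in $\beta$, it follows that $\E\langle|H/N-F'(\beta)|\rangle\to0$, where $\langle\cdot\rangle$ is the Gibbs average.

\emph{Step 1: typical samples have neighbors.} Let $w_j(\sigma)=\int\xi(R(\sigma,\tau))^jdG(\tau)$. For a smooth $\varphi:[0,1]\to[0,1]$, Gaussian integration by parts gives
\[
\E\big\langle N^{-1}H\varphi(w_2)\big\rangle=\beta\,\E\big\langle(1-w_1)\varphi(w_2)+(w_3-w_1w_2)\varphi'(w_2)\big\rangle.
\]
Since $|w_3-w_1w_2|\le2w_2$ and $|w_1|\le\sqrt{w_2}$, the concentration of $H/N$ implies
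\[
\E\big\langle(\bm\xi(q_\beta)-\sqrt{w_2})\varphi(w_2)\big\rangle\le2\sup_w|w\varphi'(w)|+o(1).
\]
For small $\gamma>0$, choose $\varphi$ equal to $1$ on $[0,\gamma]$ and to $0$ where $\sqrt w\ge\bm\xi(q_\beta)/2$, with $|w\varphi'(w)|\le C/\log(1/\gamma)$. Then
\begin{equation}\label{eq:nbr}
\limsup_{N\to\infty}\E G(w_2\le\gamma)\le C/\log(1/\gamma).
\end{equation}

\emph{Step 2: a uniform bound.} For a set $\mathcal A\subset S_N$ of positive measure, let $a$ be the mean of $G(\,\cdot\,|\mathcal A)$ and put $q=R(a,a)$. Call $\mathcal A$ \emph{$\vartheta$-flat} if the covariance matrix of this measure has operator norm at most $\vartheta$. Let $\mathcal Q\subset(0,1)^\Sp$ be compact and $\theta>0$. We claim that for some $\vartheta>0$, w.h.p., every $\vartheta$-flat set with $q\in\mathcal Q$ satisfies
\begin{equation}\label{eq:unif}
\frac1N\log\int_{\mathcal A}e^{\beta H}d\mu\le\frac\beta NH(a)-\frac12V(q)+\cP(\beta^2\xi_q)+\theta.
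\end{equation}

For a deterministic $a$, put $\tilde H_a(\tau)=H(\tau)-H(a)-\langle\nabla H(a),\tau-a\rangle$, with the Euclidean gradient. Let $T_n(a)$ be the set of $(\tau^1,\dots,\tau^n)\in S_N^n$ such that
\[
\|R(\tau^i-a,a)\|_\infty\le1/n,\qquad\|R(\tau^i-a,\tau^j-a)\|_\infty\le1/n\quad(i\ne j),
\]
and let $\mathcal Z_n(a)=\int_{T_n(a)}\exp\big(\beta\sum_i\tilde H_a(\tau^i)\big)d\mu^{\otimes n}$. On the section $\{R(\tau,a)=q\}$, the process $\tilde H_a$ has mixture $\xi_q$. Drop the constraints on pairs and project each $\tau^i$ to this section. The gradient bound and \eqref{eq:UB} then give
\[
\frac1{nN}\E\log\mathcal Z_n(a)\le-\frac12V(q)+\cP(\beta^2\xi_q)+O(1/n)+o(1).
\]

For $i\neq j$, the covariance of $\tilde H_a(\tau^i)$ and $\tilde H_a(\tau^j)$ is $N$ times a polynomial in the overlaps, which vanishes when the constrained overlaps do. So on $T_n(a)$ the sum $\sum_i\tilde H_a(\tau^i)$ has variance $O(nN)$. Hence $\frac1{nN}\log\mathcal Z_n(a)$ exceeds its mean by $\theta/2$ with probability at most $2e^{-c\theta^2nN}$. For large $n$, we can take a union bound over a $\frac1{20n}$-net of points $a$, which has at most $(Cn)^N$ elements.

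Now let $\mathcal A$ be $\vartheta$-flat, and let $a'$ be the point of the net nearest to its mean. If $\vartheta$ is small in terms of $n$, Chebyshev's inequality gives $G(\,\cdot\,|\mathcal A)^{\otimes n}(T_n(a'))\ge1/2$. On $T_n(a')$ we have $\|\sum_i(\tau^i-a')\|\le C\sqrt n$. Therefore
\[
\frac12\Big(\int_{\mathcal A}e^{\beta H}d\mu\Big)^n\le e^{n\beta H(a')+CN\sqrt n}\,\mathcal Z_n(a').
\]
For large $n$, this proves \eqref{eq:unif}.

\emph{Step 3: conclusion.} Let $\mathcal A_0$ be the set of points that have $w_2>\gamma$ and lie outside $\bigcup_{\sigma\in\C_\epsilon}B(\sigma)$. By \eqref{eq:nbr}, it is enough to show that $G(\mathcal A_0)<\gamma$ w.h.p., for each small $\gamma$. Suppose that $G(\mathcal A_0)\ge\gamma$.

If a set is not $\vartheta$-flat, split it according to the sign of its centered top principal component. Both parts have conditional mass at least $c\vartheta$, and on one of them $\|a\|^2$ increases by at least $c\vartheta^2$. After $O(\vartheta^{-2})$ such steps we reach a $\vartheta$-flat set $\mathcal A\subset\mathcal A_0$ with $G(\mathcal A)\ge c(\gamma,\vartheta)>0$. For this set, the left-hand side of \eqref{eq:unif} is $F(\beta)+o(1)$.

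Its self-overlap $q$ lies in a compact set $\mathcal Q$ that depends only on $\gamma$ and $\beta$, provided $\vartheta\le\gamma/2$. Indeed, averaging $\gamma<w_2(\sigma)\le\int R_s(\sigma,\tau)^2dG(\tau)$ over $\sigma\in\mathcal A$ gives $q_s\ge\gamma-\vartheta$. On the other hand, half of the mass of $\mathcal A$ lies in the set $\{\|\tau_s-a_s\|^2\le2(1-q_s)\}$, whose $\mu$-measure is at most $(C(1-q_s))^{(N_s-1)/2}$. Since $H\le CN$, this bounds $q_s$ away from $1$.

Put $\hat a=(a_s/\sqrt{q_s})_s\in S_N$. By homogeneity, \eqref{eq:unif} becomes
\[
F(\beta)\le\mathcal T(q)+\beta\sqrt{\xi(q)}\,\big(H(\hat a)/N-\Es\big)+\theta+o(1).
\]
Recall that $H(\hat a)\le N(\Es+o(1))$. If $\theta$ is small, Lemma \ref{lem:TAP} forces $q$ to be as close as we wish to $q_\beta$, and $H(\hat a)/N$ to $\Es$. By \eqref{eq:near}, applied with smaller $\delta$ and $\epsilon$, the point $\hat a$ is then as close as we wish to some $\sigma\in\C_\epsilon$. For small $\vartheta$, most of the mass of $\mathcal A$ therefore lies in $B(\sigma)$. This contradicts $\mathcal A\subset\mathcal A_0$.\qed

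\appendix
\section{Three inequalities}

\subsection{Proof of Lemma \ref{lem:qc}}

We have $\sqrt{UV}=\min_{\eta>0}\frac12(\eta U+V/\eta)$. For fixed $\eta$, the coordinates of $q$ separate, and the unique minimizer is $q=\eta/(\eta+L(\eta))$. The derivative in $\eta$ of the minimal value is
\[
\frac12\Big(1-\sum_sp_s\psi\big(L_s(\eta)/\eta\big)\Big),\qquad
\psi(u)=u(1+u)\log\Big(1+\frac1u\Big)-u=\int_0^1\frac{ut\,dt}{u+1-t}.
\]
As $\eta$ increases from $0$ to $\infty$, $\psi(L_s(\eta)/\eta)$ decreases from $1/2$ to $0$. Since $|p|\ge3$, the derivative changes sign exactly once, from negative to positive. So $UV$ has a unique minimizer, and the corresponding $\eta$ equals $\sqrt{V/U}=y$. Thus $\Ls=L(y)$, $\Theta(y)=yU(q_c)=\Es$, and $\sum_sp_s\psi(\ell_s)=1$. Jensen's inequality for the density $2t$ on $[0,1]$ gives $\psi(u)>3u/(6u+2)$, which proves \eqref{eq:key}.\qed

\subsection{Proof of Lemma \ref{lem:2nd}}

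We may assume that $x\ge0$. The inequality holds near $0$ because $M>0$, and it is trivial if some $x_s$ is near $1$. By compactness, it suffices to prove strict inequality with $c=0$ for $x\ne0$.

List each $\ell_s$ with multiplicity $p_s$, as $\ell_1\ge\dots\ge\ell_n$. Put $w_i=3\ell_i/(6\ell_i+2)$, so that $\sum_iw_i<1$. Since $\lambda_s=y^2p_s\ell_s(1+\ell_s)$, it is enough to show that $0$ is the only maximizer on $[0,1)^n$ of
\[
\prod_i(1+\ell_ix_i)-\sum_i\Big\{\ell_ix_i-\frac12\ell_i(1+\ell_i)\log(1-x_i^2)\Big\}.
\]
A nonzero maximizer has no zero coordinate, since the partial derivative in such a coordinate would be positive. It is therefore a critical point. This means that $T:=\prod_i(1+\ell_ix_i)>1$ equals $T_i(x_i)$ for all $i$, where
\[
T_i(x)=(1+a)^2\Big(1+\frac{x(1+ax)}{(1+a)(1-x^2)}\Big),\qquad a=\ell_ix.
\]
We claim that
\begin{equation}\label{eq:one}
\log(1+a)\le w_i\log T_i(x)\qquad\text{if }a\le4/3.
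\end{equation}
Since $1/w_i=2+2/(3\ell_i)$, we need $e^b-1\le\frac{x(1+ax)}{(1+a)(1-x^2)}$ for $b=\frac{2x}{3a}\log(1+a)\le\frac{2x}3$. As $e^b-1\le b/(1-b/2)$, it suffices to check that
\[
\frac{2(1+a)\log(1+a)}{3a}\le\frac{(1-x/3)(1+ax)}{1-x^2}.
\]
The left-hand side increases in $a$. It is less than $5/6$ at $a=1/2$ and less than $1$ at $a=4/3$. The right-hand side is always at least $5/6$, and it is at least $1$ if $a\ge1/2$. This proves \eqref{eq:one}.

Let $\gamma=2\log(7/3)$, and note that $\log T_i(x)\le\gamma$ implies $a\le4/3$. If $\log T\le\gamma$, summing \eqref{eq:one} over $i$ gives $\log T<\log T$, which is absurd. Suppose that $\log T>\gamma$. Apply \eqref{eq:one} at the point where $\log T_i=\gamma$, and use that $T_i(x)/(1+a)^2$ increases in $x$. For $i=1,2$, this gives
\[
\log(1+\ell_ix_i)\le w_i\gamma+\tfrac12(\log T-\gamma).
\]
For $i\ge3$ we have $w_i<1/3$, so $\ell_i<2/3$ and
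\[
\log(1+\ell_ix_i)\le w_i\Big(2+\frac2{3\ell_i}\Big)\log(1+\ell_i)\le w_i\Big(2\log\frac53+\frac23\Big)\le w_i\gamma.
\]
The last step uses $\log(7/5)>1/3$. Summing over $i$ again gives $\log T<\log T$.\qed

\subsection{Proof of Lemma \ref{lem:TAP}}

Write $Y=\beta\sqrt{\xi(q)}$. Suppose first that $Y\ge Y_\beta$. Taking $x=0$ in the definition of $\cP$ gives $\mathcal T(q)\le\TAP(\Es,q)$. The latter function attains its maximum on $\{Y\ge Y_\beta\}$, since it tends to $-\infty$ as $\max_sq_s\to1$. At a maximizer, the gradient \eqref{eq:grad} is parallel to $p$. So $\Gamma=L(\eta)$ for some $\eta\in\R$, and $Y^2\xi(1+L(\eta)/Y)=\beta^2$.

If $Y>Y_\beta$, this equation forces $\eta>y$, and hence $\Theta(\eta)>\Es$. But in that case the gradient vanishes, which means $\Theta(\eta)=\Es$. Therefore $Y=Y_\beta$, $\eta=y$ and $q=q_\beta$. So $q_\beta$ is the only maximizer, and its value is $F(\beta)$.

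Now suppose that $Y\le Y_\beta$. Let $q'=\max(q,q_\beta)$. Use $m=y/Y_\beta$ and $x=(q'-q)/(1-q)$ in the definition of $\cP$. This gives $\beta^2-2\mathcal T(q)\ge\mathcal J(Y,q)$, where
\begin{align*}
\mathcal J(Y,q)={}&\bm\beta^2\xi(q')+mY^2-2Y\Es\\
&+\sum_s\Big\{Y^2p_s\frac{1-\bm q_s'-mq_s}{q_s}-\lambda_s\log(1-q_s')-\frac{\lambda_s}m\log\frac{1-\bm q'_s-mq_s}{1-q_s'}\Big\}.
\end{align*}
Regard $Y$ as a fixed parameter. If $q_s>q_{\beta,s}$, then
\[
\frac{\partial\mathcal J}{\partial\log q_s}=\bm p_s\beta^2\xi(q')-\frac{Y^2p_s}{q_s}+\frac{\lambda_sq_s}{1-q_s}
\ge p_sY_\beta\big\{(Y_\beta-y)-(Y_\beta+\Ls_s)+(\Ls_s+y)\big\}=0.
\]
Hence $\mathcal J(Y,q)\ge\mathcal J(Y,\hat q)$ for $\hat q=\min(q,q_\beta)$. Put $\hat c=q_c\hat q/q_\beta$. Using $1-\bm q_\beta=mq_\beta/q_c$, we find
\[
\mathcal J(Y,\hat q)=\mathcal J_0+mY^2U(\hat c)+\frac{V(\hat c)}m-2Y\Es,\qquad\mathcal J_0=\bm\beta^2\xi(q_\beta)-\sum_s\lambda_s\phi_m(q_{\beta,s}).
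\]
At $(Y,q)=(Y_\beta,q_\beta)$ we have $x=0$ and $\hat c=q_c$, so this identity reads $\beta^2-2F(\beta)=\mathcal J_0$. In particular $\cP(\beta^2\xi)\le F(\beta)$, by taking $x=q_\beta$ in the definition of $\cP$.

If $Y<Y_\beta$, then $\hat c\ne q_c$. By Lemma \ref{lem:qc},
\[
mY^2U(\hat c)+V(\hat c)/m\ge2Y\sqrt{U(\hat c)V(\hat c)}>2Y\Es,
\]
and therefore $\mathcal T(q)<F(\beta)$.\qed

\end{document}
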